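\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Smallest Monochromatic Non-$r$-Colorable Subgraphs Can Be Exponentially Large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every $k$-edge-coloring of $K_{r^k+1}$ has a monochromatic subgraph that is not $r$-colorable, and Alon asked how small such a subgraph can be found. We show that for every $r\ge1024$ one may need $r^{\Omega(k)}$ vertices, which is best possible up to the constant in the exponent. In contrast, for $r=2$ a number of vertices polynomial in $k$ always suffices.
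\end{abstract}

\maketitle

\section{Introduction}

The edges of $K_{2^k}$ can be split into $k$ bipartite graphs, but those of $K_{2^k+1}$ cannot. So every $k$-edge-coloring of $K_{2^k+1}$ contains a monochromatic odd cycle, and it is natural to ask whether this always has a short certificate.

\begin{problem}[Erd\H{o}s--Graham~\cite{EG}]\label{prob:EG}
Determine the least $L(k)$ such that a monochromatic odd cycle on at most $L(k)$ vertices appears in every $k$-edge-coloring of $K_{2^k+1}$.
\end{problem}

Day and Johnson~\cite{DJ} proved that $L(k)\ge2^{\Omega(\sqrt{\log k})}$. Gir\~ao and Hunter~\cite{GH} obtained the first nontrivial upper bound, and Janzer and Yip~\cite{JY} improved it to $O(k^{3/2}2^{k/2})$. Much larger complete graphs were treated in~\cite{ACJMR}.

For every $r\ge2$, the same pigeonhole argument shows that some color class of a $k$-edge-colored $K_{r^k+1}$ has chromatic number greater than $r$. Alon asked how small a monochromatic subgraph with this property one can guarantee (see~\cite{LX}). Luo and Xu~\cite{LX} studied the question with size measured by diameter. They showed that the optimal diameter $L_r(k)$ lies between $2^{\Omega(\sqrt{\log k})}$ and $O(k^{3/2}r^{k/2}\log r)$. A subgraph of small diameter may still contain almost every vertex, and here we measure size by the number of vertices, as in \cref{prob:EG}.

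\begin{problem}\label{prob:order}
Determine the least $M_r(k)$ such that every $k$-edge-coloring of $K_{r^k+1}$ contains a monochromatic subgraph $H$ with $\chi(H)\ge r+1$ and $|V(H)|\le M_r(k)$.
\end{problem}

Thus $M_2(k)=L(k)$. A minimal such $H$ is connected, so $M_r(k)\ge L_r(k)$. For $r\ge3$, the best bounds we are aware of are the resulting lower bound $2^{\Omega(\sqrt{\log k})}$ and the trivial upper bound $r^k+1$. Our main result is that, for large $r$, the trivial bound has the right form.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that $M_r(k)>r^{ck}$ for all $r\ge1024$ and $k\ge1$. Consequently, $M_r(k)=r^{\Theta(k)}$ in this range.
\end{theorem}

The colorings we construct are not confined to the threshold $r^k+1$. We deduce \cref{thm:main} from the following statement about larger complete graphs.

\begin{theorem}\label{thm:gen}
There is an absolute constant $c>0$ with the following property. Let $r\ge1024$ be a power of $1024$, and let $k,s$ be positive integers with $s\le(k\log_2r)/320$. Then some complete graph on at least $(3/2)^sr^k$ vertices has a $k$-edge-coloring in which every monochromatic subgraph on at most $r^{ck/s}$ vertices is $r$-colorable.
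\end{theorem}

The constructions of~\cite{DJ,LX} add one color at a time, and their obstructions are long cycles or chains of cliques. Ours works differently. The vertices are small boxes in the grid $[r]^k$, and there are more boxes than grid points. Boxes that are disjoint can be separated in some coordinate at no cost. Each pair of intersecting boxes is charged to one coordinate, which leaves a sparse list-coloring problem for each color. By the pigeonhole principle these $k$ problems cannot all be solvable. We arrange, however, that each of them branches like a tree up to an exponential scale, so that all its small subproblems are solvable.

Using sparseness to get local colorability goes back to Erd\H{o}s~\cite{Erdos}, and a pigeonhole principle supported on an expander is a familiar device in proof complexity~\cite{BW}. The difficulty here is to realize this behavior inside the grid, for all colors at once and with $r$ fixed.

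Some lower bound on $r$ is necessary in \cref{thm:main}. To show this, we include a short proof of a polynomial bound for $r=2$, making no attempt to optimize the exponent.

\begin{proposition}\label{prop:two}
We have $M_2(k)=O(k^6)$.
\end{proposition}

\cref{sec:prelims} collects some operations on colorings and an isoperimetric inequality. We prove \cref{thm:main,thm:gen} in \cref{sec:lb} and \cref{prop:two} in \cref{sec:two}. \cref{sec:conclusion} lists a consequence and what remains open.

\section{Preliminaries}\label{sec:prelims}

We write $[m]=\{1,\dots,m\}$. The word \emph{color} always refers to an edge color, and a proper vertex coloring is said to assign \emph{values} to the vertices.

\subsection{Good colorings}

\begin{definition}
An edge-coloring of a complete graph is \emph{$(r,M)$-good} if every monochromatic subgraph on at most $M$ vertices is $r$-colorable.
\end{definition}

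For example, a monochromatic $K_r$ is $(r,M)$-good for every $M$. Goodness passes to complete subgraphs.

\begin{lemma}\label{lem:ops}
Suppose that $K_n$ has an $(r,M)$-good coloring with $k$ colors.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $K_{n'}$ has an $(r,M)$-good coloring with $k'$ colors, then $K_{nn'}$ has one with $k+k'$ colors.
\item If $k=tk'$, then $K_n$ has an $(r^t,M)$-good coloring with $k'$ colors.
\item If $R\ge r$, then $K_{n+R^k-r^k}$ has an $(R,M)$-good coloring with $k$ colors.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use disjoint palettes. Give the edge between $(x,x')$ and $(y,y')$ the color of $xy$ if $x\ne y$, and the color of $x'y'$ otherwise. Each color class maps homomorphically to a color class of one factor.

For (ii), merge the colors in groups of $t$. A union of $t$ graphs that are $r$-colorable is $r^t$-colorable.

For (iii), add the points of $[R]^k\setminus[r]^k$ as new vertices. Join two new vertices in a color $i$ such that their $i$th coordinates differ. Join a new vertex to all old vertices in a color $i$ such that its $i$th coordinate exceeds $r$. In a subgraph of color $i$ on at most $M$ vertices, give the old vertices a proper assignment of values from $[r]$, and give each new vertex its $i$th coordinate.
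\end{proof}

\subsection{An isoperimetric inequality}

Let $U$ be a nonempty subset of a finite product set. For $u\in U$, let $d_U(u)$ be the number of coordinates $i$ such that some point of $U$ differs from $u$ in coordinate $i$ and nowhere else. We need the following standard form of the edge-isoperimetric inequality.

\begin{lemma}\label{lem:iso}
We have $\sum_{u\in U}d_U(u)\le|U|\log_2|U|$.
\end{lemma}

\begin{proof}
Let $u$ be uniform in $U$, and let $\mathrm H$ denote entropy in bits. The chain rule gives
\[\log_2|U|=\mathrm H(u)\ge\sum_i\mathrm H\bigl(u_i\mid(u_j)_{j\ne i}\bigr).\]
When coordinate $i$ is counted by $d_U(u)$, the conditional distribution of $u_i$ is uniform on at least two values. So the right-hand side is at least $\mathbb E\,d_U(u)$.
\end{proof}

\section{Proof of \texorpdfstring{\cref{thm:main}}{the main theorem}}\label{sec:lb}

Put $\eps=2^{-90}$. The main work is the case $r=1024$.

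\begin{proposition}\label{prop:base}
For every $m\ge1$, some complete graph on at least $\frac32\cdot1024^{32m}$ vertices has a $(1024,2^{\eps m})$-good coloring with $32m$ colors.
\end{proposition}

\subsection{The construction}

Let $A=\mathbb F_2^5$ and $\Sigma=A\times A$, so that $|\Sigma|=1024$. For nonzero $d\in A$, let
\[\Lambda_d=\{0,d\}\times\{0,d\}.\]
These are $31$ subgroups of $\Sigma$ of order $4$, and any two of them meet only in $0$.

The colors are the pairs $(\alpha,j)\in A\times[m]$. Those with first entry $\alpha$ form \emph{block $\alpha$}. A \emph{site} is a point $z=(z_{\alpha,j})\in\Sigma^{A\times[m]}$, and $N=1024^{32m}$ is the number of sites. Let $\sigma(z)\in A$ be the sum of the first components of all the entries of $z$.

For $\alpha\in A$, the \emph{$\alpha$-view} of $z$ is the family of cosets
\[\bigl(z_{\beta,j}+\Lambda_{\alpha+\beta}\bigr)_{\beta\ne\alpha,\ j\in[m]}.\]
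So the $\alpha$-view ignores block $\alpha$, and sees block $\beta$ modulo $\Lambda_{\alpha+\beta}$. For each $\alpha$ and each possible $\alpha$-view, choose an element of $[m]$ uniformly at random, all choices being independent. Write $f_\alpha(z)$ for the element attached to the $\alpha$-view of $z$. The \emph{center} of $z$ is the color
\[\bigl(\alpha,f_\alpha(z)\bigr),\qquad\text{where }\alpha=\sigma(z).\]

Let $\sigma(z)=\alpha$ and $\beta\ne\alpha$. The \emph{box} $B(z,\beta)$ consists of the $16$ sites obtained from $z$ by adding arbitrary elements of $\Lambda_{\alpha+\beta}$ to the two entries indexed by $(\alpha,f_\alpha(z))$ and $(\beta,f_\beta(z))$. We call $\{\alpha,\beta\}$ its \emph{type}. A box is a product of subsets of $\Sigma$, one for each color $c$, and we call the factor indexed by $c$ its \emph{$c$-list}. Two of the lists have four elements, and the others have one.

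\begin{lemma}\label{lem:boxes}
For every choice of the functions $f_\alpha$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On a box of type $\{\alpha,\beta\}$, the $\alpha$-view and the $\beta$-view are constant.
\item The boxes containing a site $z$ are exactly the $31$ boxes $B(z,\beta)$ with $\beta\ne\sigma(z)$. Hence there are $31N/16$ boxes.
\item If two distinct boxes contain a site $z$ with center $c$, then their $c$-lists meet only in $z_c$, and they share no other site.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from the definition of a view. In particular, $f_\alpha$ and $f_\beta$ are constant on a box of type $\{\alpha,\beta\}$.

A site $z'\in B(z,\beta)$ has $\sigma(z')=\alpha$ if the two added elements have equal first components, and $\sigma(z')=\beta$ otherwise. By (i), the box $B(z,\beta)$ equals $B(z',\beta)$ in the first case and $B(z',\alpha)$ in the second. This gives (ii).

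For (iii), let $\sigma(z)=\alpha$ and let the boxes be $B(z,\beta)$ and $B(z,\gamma)$. Their $c$-lists are $z_c+\Lambda_{\alpha+\beta}$ and $z_c+\Lambda_{\alpha+\gamma}$. For every other color, at least one of the two lists is a singleton.
\end{proof}

We color the complete graph whose vertices are the boxes as follows.
\begin{itemize}
\item Two disjoint boxes have disjoint $c$-lists for some color $c$. Join them in such a color.
\item Two boxes that meet in a site $z$ are joined in the color given by the center of $z$.
\end{itemize}

\subsection{Cores}

The only obstructions to local colorability are of the following kind.

\begin{definition}
Let $c$ be a color. A nonempty set $X$ of boxes is a \emph{$c$-core} if, for every $B\in X$ and every $a$ in the $c$-list of $B$, some site $z\in B$ with center $c$ and $z_c=a$ lies in another box of $X$.
\end{definition}

\begin{lemma}\label{lem:peel}
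If a set $X$ of boxes contains no $c$-core, then the edges of color $c$ inside $X$ form a $1024$-colorable graph.
\end{lemma}

\begin{proof}
We show by induction on $|X|$ that there is a proper assignment in which each box receives a value from its $c$-list. If $X$ is nonempty, choose $B$ and $a$ for which the definition of a core fails. Apply induction to $X\setminus\{B\}$, and give $B$ the value $a$.

Let $B'\in X$ be joined to $B$ in color $c$. If the two boxes are disjoint, then so are their $c$-lists. Otherwise they meet in a site $z$ with center $c$. Their $c$-lists then share only $z_c$, and $z_c\ne a$ by the choice of $a$. In both cases the value of $B'$ is not $a$.
\end{proof}

The next lemma is the heart of the proof. Starting from one box of a core, we grow a binary tree of further boxes. Each branching step uses a new value of one of the random functions, and a branch can stop only when that value points back toward the part already explored. By \cref{lem:iso}, this is unlikely at most nodes unless the tree is exponentially large.

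\begin{lemma}\label{lem:key}
Fix a site $z_0$, let $\alpha=\sigma(z_0)$, and fix $\beta_0\ne\alpha$. Let $c$ be the center of $z_0$. The probability that $B(z_0,\beta_0)$ belongs to a $c$-core of size at most $2^{\eps m}$ is at most $1/255$.
\end{lemma}

\begin{proof}
Condition on the function $f_\alpha$, which fixes $c$. For $\gamma\ne\alpha$, write $z^\gamma$ for the restriction of a site $z$ to the blocks other than $\alpha$ and $\gamma$.

\medskip\noindent\emph{The exploration.}
A \emph{node} is a pair $(z,\beta)$, where $z$ is a site with center $c$ and $\beta\ne\alpha$. We call $\beta$ its \emph{label}. We start with the root $(z_0,\beta_0)$ and process the nodes in the order in which they are created.

To process $(z,\beta)$, first form the set $D(z,\beta)$ of all $j\in[m]$ with the following property: for some $\gamma\notin\{\alpha,\beta\}$ and some node $(z',\beta')$ created so far, $z^\gamma$ and $(z')^\gamma$ differ in the entry $(\beta,j)$ and nowhere else. Then reveal $j=f_\beta(z)$.

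If $j\in D(z,\beta)$, the node is a leaf. Otherwise we give it two children $(z_1,\beta_1)$ and $(z_2,\beta_2)$, created in this order. Writing $d=\alpha+\beta$, they are required to satisfy
\begin{equation}\label{eq:children}
z_1,z_2\in B(z,\beta),\qquad (z_1)_c=z_c+(d,0),\qquad (z_2)_c=z_c+(d,d),\qquad \beta_1,\beta_2\notin\{\alpha,\beta\}.
\end{equation}
Since $\sigma(z_1)=\sigma(z_2)=\alpha$, the $(\beta,j)$-entry of each child site is $z_{\beta,j}+(d,0)$ or $z_{\beta,j}+(d,d)$. In particular, it differs from $z_{\beta,j}$. There are $(2\cdot30)^2=3600$ ways to choose the children, and the next three claims hold however the choices are made.

\medskip\noindent\emph{Claim 1. If $(z',\beta')$ is a child of $(z,\beta)$, then $(z')^\beta=z^\beta$. For $\gamma\notin\{\alpha,\beta\}$, the point $(z')^\gamma$ differs from $(z'')^\gamma$ for every node $(z'',\beta'')$ created before $(z,\beta)$ was processed.}

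The sites $z$ and $z'$ differ only in the entries $c$ and $(\beta,j)$, which gives the first assertion. For $\gamma\notin\{\alpha,\beta\}$, the points $z^\gamma$ and $(z')^\gamma$ differ exactly in the entry $(\beta,j)$. So $(z')^\gamma=(z'')^\gamma$ would put $j$ in $D(z,\beta)$, and $(z,\beta)$ would be a leaf.

\medskip\noindent\emph{Claim 2. Two distinct nodes with the same label $\gamma$ have different $\gamma$-views.}

Suppose first that they are siblings, with a parent of label $\beta\ne\gamma$. Their $c$-entries differ by a nonzero element of $\Lambda_{\alpha+\beta}$. This element is not in $\Lambda_{\alpha+\gamma}$, so the $\gamma$-views differ.

Otherwise the later node has a parent of label other than $\gamma$. By Claim 1, the two sites differ in some entry $(\beta,j)$ with $\beta\notin\{\alpha,\gamma\}$. Throughout the exploration, entries in block $\beta$ are changed only by elements of $\Lambda_{\alpha+\beta}$. Since $\Lambda_{\alpha+\beta}\cap\Lambda_{\gamma+\beta}=\{0\}$, the $\gamma$-views again differ.

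\medskip
Claim 2 has two consequences. Each value $f_\beta(z)$ that we reveal is uniform in $[m]$, conditionally on everything revealed before. Also, by \cref{lem:boxes}(i), distinct nodes $(z,\beta)$ give distinct boxes $B(z,\beta)$.

\medskip\noindent\emph{Claim 3. If the exploration ends with $v$ nodes, then $\sum|D(z,\beta)|\le186\,v\log_2v$, where the sum is over all nodes.}

Fix $\gamma\ne\alpha$, and let $U_\gamma$ be the set of points $z^\gamma$ arising from nodes. We check that each point of $U_\gamma$ arises from at most six nodes. Call a node \emph{new} if it is the root or its parent has a label other than $\gamma$. By Claim 1, two new nodes can give the same point only if they are siblings. Every other node gives the same point as its parent. That parent has label $\gamma$, so it is new by \eqref{eq:children}. Thus a point arises from at most two new nodes and their at most four children.

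Now $|D(z,\beta)|\le\sum_{\gamma\ne\alpha}d_{U_\gamma}(z^\gamma)$. By \cref{lem:iso}, the sum over all nodes is at most $31\cdot6\cdot v\log_2v$.

\medskip\noindent\emph{A small core forces many unlikely leaves.}
Suppose that $B(z_0,\beta_0)$ lies in a $c$-core $X$ with $|X|\le2^{\eps m}$. We can then run the exploration so that $B(z,\beta)\in X$ for every node. Indeed, apply the definition of a core to $B(z,\beta)$ and to the two values $z_c+(d,0)$ and $z_c+(d,d)$. This supplies sites $z_1,z_2$ with center $c$ and further boxes of $X$ through them. By \cref{lem:boxes}(ii), these boxes are $B(z_1,\beta_1)$ and $B(z_2,\beta_2)$ with $\beta_1,\beta_2\notin\{\alpha,\beta\}$.

Distinct nodes give distinct boxes, so this exploration ends with $v\le2^{\eps m}$ nodes. It is a full binary tree, and so has $(v+1)/2$ leaves. Let $\delta=2^{-80}$, and call a leaf \emph{rare} if $|D(z,\beta)|\le\delta m$. By Claim 3, the number of nodes with $|D(z,\beta)|>\delta m$ is at most
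\[\frac{186\,v\eps m}{\delta m}<\frac v4.\]
Hence at least $v/4$ leaves are rare.

\medskip\noindent\emph{The union bound.}
Record the exploration by a \emph{script} of $v$ symbols, one for each node in the order of processing. A symbol either says ``rare leaf'', or says ``other leaf'', or names one of the $3600$ choices of children. There are at most $3602^v\le2^{12v}$ scripts of length $v$.

Fix a script with at least $v/4$ rare leaves. Run the exploration using its choices of children, and stop as soon as the outcome disagrees with the script. When a node is reached, its set $D(z,\beta)$ is determined by the script and the values revealed earlier, while $f_\beta(z)$ is uniform by Claim 2. So at a node marked as a rare leaf, the conditional probability of agreeing with the script is at most $\delta$. The whole script is therefore realized with probability at most $\delta^{v/4}=2^{-20v}$. Summing over scripts, the probability in the lemma is at most
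\[\sum_{v\ge1}2^{12v}\,2^{-20v}=\frac1{255}.\qedhere\]
\end{proof}

\begin{proof}[Proof of \cref{prop:base}]
Call a box \emph{bad} if, for some color $c$, it lies in a $c$-core of size at most $2^{\eps m}$. Such a box contains a site $z_0$ with center $c$, so it equals $B(z_0,\beta_0)$ for some $\beta_0\ne\sigma(z_0)$. There are $31N$ pairs $(z_0,\beta_0)$. By \cref{lem:key}, the expected number of bad boxes is at most $31N/255$.

Fix the functions $f_\alpha$ so that there are at most this many, and delete the bad boxes. The number of boxes left is at least
\[\left(\frac{31}{16}-\frac{31}{255}\right)N>\frac32N.\]
A set of at most $2^{\eps m}$ remaining boxes contains no $c$-core for any color $c$. By \cref{lem:peel}, the coloring on the remaining boxes is $(1024,2^{\eps m})$-good.
\end{proof}

\subsection{Other values of \texorpdfstring{$r$}{r}}

\begin{proof}[Proof of \cref{thm:gen}]
Write $r=1024^t$, so that $kt\ge32s$. Let $m=\lfloor kt/(32s)\rfloor\ge kt/(64s)$. Using \cref{lem:ops}(i), take the product of $s$ copies of the coloring from \cref{prop:base} and $kt-32ms$ copies of a monochromatic $K_{1024}$. This gives a $(1024,2^{\eps m})$-good coloring with $kt$ colors on at least $(3/2)^sr^k$ vertices. By \cref{lem:ops}(ii), the same complete graph has an $(r,2^{\eps m})$-good coloring with $k$ colors. Finally,
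\[2^{\eps m}\ge2^{\eps kt/(64s)}=r^{\eps k/(640s)}.\qedhere\]
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Let $c=\eps/1280$. If $k<32$, then $M_r(k)\ge r+1>r^{ck}$. Otherwise, let $r_0$ be the largest power of $1024$ not exceeding $r$, and note that $r_0^2\ge r$. The preceding proof with $s=1$ gives an $(r_0,M)$-good $k$-edge-coloring on more than $r_0^k$ vertices, where $M=r_0^{\eps k/640}\ge r^{ck}$. By \cref{lem:ops}(iii), there is an $(r,M)$-good $k$-edge-coloring on more than $r^k$ vertices. Hence $M_r(k)>r^{ck}$.
\end{proof}

\section{The case \texorpdfstring{$r=2$}{r=2}}\label{sec:two}

This section is independent of \cref{sec:lb}. As in~\cite{JY,LX}, we represent the color classes geometrically and take a tensor product. We then count dimensions, in the spirit of Haemers' rank bound~\cite{Haemers}. The passage from unit vectors to subspaces through anticommuting matrices is Tsirelson's construction~\cite{Tsirelson}.

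\begin{lemma}\label{lem:rep}
Let $\lambda$ be a sufficiently large integer. Let $G$ be a graph on at most $2^\lambda$ vertices with no odd cycle of length at most $\lambda^6$. Then $\chi(G)\le3\lambda$. Moreover, there are nonzero Euclidean spaces $E,F$, and for each vertex $x$ a subspace $E_x\subseteq E$ of dimension $\frac12\dim E$ and a linear map $T_x\colon E_x\to F$ with $\|T_x\|^2\le54\lambda^{-3}$, such that
\[\langle a,b\rangle+\langle T_xa,T_yb\rangle=0\qquad\text{whenever }xy\in E(G),\ a\in E_x,\ b\in E_y.\]
\end{lemma}

\begin{proof}
Let $\rho=\lfloor(\lambda^6-1)/2\rfloor$. If $xy$ is an edge and one of $\dist(x,z),\dist(y,z)$ is less than $\rho$, then these two distances differ by exactly one.

\medskip\noindent\emph{Subspaces.}
Put $\tau=\lambda/\rho\le3\lambda^{-5}$ and $g(t)=\max\{e^{-\tau t}-e^{-\lambda},0\}$. Define $v_x\in\mathbb R^{V(G)}$ by $v_x(z)=(-1)^tg(t)$ with $t=\dist(x,z)$, taking $v_x(z)=0$ if there is no path. Then $\|v_x\|\ge1/2$. Since $g(t)-g(t+1)\le\tau(g(t)+e^{-\lambda})$, every edge $xy$ satisfies
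\[\|v_x+v_y\|\le\tau\bigl(\|v_x\|+\|v_y\|+\tfrac12\bigr)\le3\tau\max\{\|v_x\|,\|v_y\|\}.\]
The unit vectors $u_x=v_x/\|v_x\|$ therefore satisfy $\|u_x+u_y\|\le6\tau$ on edges.

Choose pairwise anticommuting, traceless, symmetric involutions $\gamma_z$, for $z\in V(G)$, on a Euclidean space $E$. One can take the tensor products $Z\otimes\dots\otimes Z\otimes X\otimes I\otimes\dots\otimes I$ of the real Pauli matrices. Then $(\sum_zw(z)\gamma_z)^2=\|w\|^2I$ for every real vector $w$. So $\Gamma_x=\sum_zu_x(z)\gamma_z$ is a traceless symmetric involution, and $\|\Gamma_x+\Gamma_y\|\le6\tau$ on edges. Let $E_x$ be the $+1$ eigenspace of $\Gamma_x$.

\medskip\noindent\emph{Clusters.}
We use the usual ball-growing argument. Given a set $U$ of vertices, pick $z\in U$, and take the least $t\ge0$ such that the ball of radius $2t+2$ about $z$ contains at most twice as many points of $U$ as the ball of radius $2t$. Then $t\le\lambda$. Make the points of $U$ in the smaller ball a \emph{cluster} with base point $z$, remove from $U$ the points in the larger ball, and continue until $U$ is empty.

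This covers at least half of the original set by clusters at pairwise distance at least $3$. Repeating on the uncovered vertices, we partition $V(G)$ into clusters in at most $\lambda+1$ rounds. Say that $x$ is \emph{near} a cluster if it is within distance $1$ of it. Each vertex is near at most one cluster from each round.

If $x$ is near a cluster $C$ with base point $z$, put
\[s_C(x)=(-1)^{\dist(x,z)},\qquad\Delta_{x,C}=\Gamma_x-s_C(x)\Gamma_z.\]
Then $\|\Delta_{x,C}\|\le6\tau(2\lambda+1)\le\theta$, where $\theta=54\lambda^{-4}$. Adjacent vertices near $C$ have opposite signs. Labeling each vertex by the round of its cluster and its sign there shows that $\chi(G)\le2\lambda+2\le3\lambda$.

\medskip\noindent\emph{The maps.}
Let $F$ be the orthogonal sum of copies of $E\oplus E$, one for each pair $(C,s)$ with $C$ a cluster and $s=\pm1$. For $a\in E_x$, the nonzero components of $T_xa$ are
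\begin{align*}
\tfrac12\bigl(\theta^{-1/2}\Delta_{x,C}\,a,\ \theta^{1/2}a\bigr)&\quad\text{at }(C,s_C(x)),\text{ for the cluster $C$ containing $x$},\\
-\tfrac12\bigl(\theta^{1/2}a,\ \theta^{-1/2}\Delta_{x,C}\,a\bigr)&\quad\text{at }(C,-s_C(x)),\text{ for each cluster $C$ that $x$ is near}.
\end{align*}
There are at most $\lambda+2$ of them, each of squared norm at most $\theta\|a\|^2/2$. So $\|T_x\|^2\le\lambda\theta=54\lambda^{-3}$.

Let $xy$ be an edge, $a\in E_x$ and $b\in E_y$. Only two summands contribute to $\langle T_xa,T_yb\rangle$: the one at $(C,s_C(x))$ with $x\in C$, and the one at $(C,s_C(y))$ with $y\in C$. Each contributes
\[-\tfrac14\bigl\langle a,(\Delta_{x,C}+\Delta_{y,C})b\bigr\rangle=-\tfrac14\bigl\langle a,(\Gamma_x+\Gamma_y)b\bigr\rangle=-\tfrac12\langle a,b\rangle.\qedhere\]
\end{proof}

\begin{proof}[Proof of \cref{prop:two}]
Let $k$ be large and $\lambda=k+1$. Suppose that the color classes $G_1,\dots,G_k$ of $K_{2^k+1}$ have no odd cycle of length at most $\lambda^6$. Apply \cref{lem:rep} to each $G_i$, obtaining $E_i$, $F_i$, $E_{i,x}$ and $T_{i,x}$. Each subspace $W_x=\bigotimes_iE_{i,x}$ has dimension $2^{-k}\dim\bigotimes_iE_i$. As there are $2^k+1$ of them, there are vectors $a_x\in W_x$, not all zero, with $\sum_xa_x=0$.

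Define $J_{i,x}\colon E_{i,x}\to E_i\oplus F_i$ by $J_{i,x}a=(a,T_{i,x}a)$. Put $\phi_x=(\bigotimes_iJ_{i,x})a_x$ and $\phi=\sum_x\phi_x$. If $xy$ has color $i$, then $J_{i,x}$ and $J_{i,y}$ have orthogonal images. So the $\phi_x$ are pairwise orthogonal, and $\|\phi\|^2=\sum_x\|\phi_x\|^2>0$.

Let $\Pi_i$ project the $i$th tensor factor onto $F_i$. The component of $\phi$ in $\bigotimes_iE_i$ is $\sum_xa_x=0$, so $\|\phi\|^2\le\sum_i\|\Pi_i\phi\|^2$. The vectors $\Pi_i\phi_x$ and $\Pi_i\phi_y$ are orthogonal whenever $xy$ has a color other than $i$. Splitting the vertices into at most $3\lambda$ independent sets of $G_i$ and using Cauchy--Schwarz, we obtain
\[\|\Pi_i\phi\|^2\le3\lambda\sum_x\|\Pi_i\phi_x\|^2\le3\lambda\cdot54\lambda^{-3}\sum_x\|\phi_x\|^2.\]
Summing over $i$ gives $\|\phi\|^2\le(162/\lambda)\|\phi\|^2$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

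\cref{thm:main} has a consequence for Ramsey numbers. If $H$ is connected and $\chi(H)>r$, the standard product construction gives $R_{k+1}(H)\ge r^k(|V(H)|-1)+1$. For $r=2$ and sufficiently long odd cycles this is exact, by a theorem of Jenssen and Skokan~\cite{JS}. For $r\ge1024$ it cannot be exact unless $H$ is exponentially large in $k$. Indeed, suppose that $|V(H)|\le r^{ck}$, and blow up each vertex of our coloring of $K_{r^k+1}$ into a clique of $|V(H)|-1$ vertices in a new color. There is no monochromatic $H$, so $R_{k+1}(H)\ge(r^k+1)(|V(H)|-1)+1$.

Several questions remain. We have not determined the behavior of $M_r(k)$ for $3\le r<1024$. The constant $1024$ is a matter of convenience, but the method needs more boxes through each site than there are sites in a box, with lists that pairwise share only one value. We do not see how to achieve anything similar for $r=3$. It would be very interesting to find the least $r$ for which $M_r(k)$ is exponential in $k$. Our constant $c$ is also tiny, and we do not know whether $M_r(k)\le r^{(1-\eta)k}$ for some $\eta>0$ and all large $k$.

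Finally, our lower bound concerns the number of vertices only, and gives no new information about the diameter $L_r(k)$ studied in~\cite{LX}. It does show that, for large $r$, a subexponential upper bound on the diameter could not be strengthened to one on the number of vertices.

\end{document}
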